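\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\ie{\emph{i.e.}}
\def\leq{\leqslant}
\def\geq{\geqslant}
\def\lra{\longrightarrow}
\def\iso{\cong}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\T{\mathbb{T}}
\def\G{\mathbf{G}}
\def\cO{\mathcal{O}}
\def\m{\mathfrak{m}}
\def\fa{\mathfrak{a}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{Finite group schemes over Lubin-Tate spectra}
\author{Claude}
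\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 55P43, 14L15; Secondary 55N22, 55P35, 55S12}
\keywords{Lubin-Tate spectra, finite group schemes, Hopf-Galois
extensions, power operations}

\begin{abstract}
Let $E$ be a Lubin-Tate spectrum of height $n$ with algebraically
closed residue field. We show that every finite commutative Hopf
algebra over $E$ with non-zero Euler characteristic is the cochain
algebra of a $\pi$-finite loop space. This classifies the finite flat
group schemes over $E$, and it is the analogue at height $n$ of
Cartier's theorem in characteristic zero. It follows that every
Hopf-Galois extension of $E$ with such a Hopf algebra is trivial, and
that a loop space whose Morava $K$-theory is finite and even is
$K(n)$-equivalent to a $\pi$-finite space. There is no restriction on
the prime or the height.
\end{abstract}

\maketitle

\section{Introduction}

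Fix a prime $p$, an integer $n\geq1$ and an algebraically closed field
$k$ of characteristic $p$. Let $E=E(k)$ be the Lubin-Tate spectrum of
the height $n$ Honda formal group over $k$, so that
\[
\pi_*(E)=Wk[[u_1,\ldots,u_{n-1}]][u^{\pm1}].
\]
For $k=\bar\F_p$ this is the spectrum $E_n^{\mathrm{nr}}$, which
Rognes~\cite[conjecture~1.4]{Ro} proposed as the separable closure of
the $K(n)$-local sphere. Baker and Richter~\cite{BR} proved his
conjecture at odd primes, and Mathew~\cite{Ma} proved it at all primes.
Building on~\cite{BSY,BCSY}, Keidar~\cite[theorem~B]{Ke} has shown that
it remains true when the Galois groups are allowed to be $\pi$-finite
loop spaces.

These theorems concern torsors under constant groups. Over an
algebraically closed field of characteristic zero nothing else has to
be considered, because by Cartier's theorem every finite group scheme
is constant. The ring $\pi_0(E)$ is very far from having this property.
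Every $p$-divisible group over $k$ lifts to it, and already $\mu_p$ has
infinitely many torsors. We determine what happens over $E$ itself.

Call a space $X$ \emph{admissible} if it has finitely many components,
its homotopy groups $\pi_j(X)$ are finite $p$-groups for
$1\leq j\leq n$, and they vanish for $j>n$. If $X$ is an admissible
loop space, the work of Ravenel and Wilson~\cite{RW} and of Hopkins,
Ravenel and Wilson~\cite{HRW} shows that $E^X=F(X_+,E)$ is the ring of
functions on a finite flat group scheme over $E$. We prove that there
are no others.

\begin{thm}\label{thm:main}
For a finite Hopf algebra $H$ over $E$ the following are equivalent.
\begin{itemize}
\item[(a)] The Euler characteristic of $H$ is not zero.
\item[(b)] The module $\pi_*(H)$ is free and concentrated in even
degrees.
\item[(c)] The loop space $X=\Map(H,E)$ is admissible, and the
evaluation map $H\lra E^X$ is an equivalence.
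\end{itemize}
The functor $X\mapsto E^X$ is an anti-equivalence from the
$\infty$-category of admissible loop spaces to the $\infty$-category of
these Hopf algebras.
\end{thm}

The group law is not assumed to be commutative. Some hypothesis is
needed, as $E^{S^3}$ shows, and we do not classify the Hopf algebras of
Euler characteristic zero. The functor $X\mapsto E^X$ was known to be
fully faithful on admissible spaces, by work of Hopkins and
Lurie~\cite[section~5.4]{HL} and of Burklund, Schlank and
Yuan~\cite[section~1.2]{BSY}. What is new is the implication from (a)
or (b) to (c), which identifies its image on group objects.

One consequence extends the theorem of Baker and Richter from Galois
extensions to Hopf-Galois extensions in the sense
of~\cite[section~12.1]{Ro}.

\begin{cor}\label{cor:torsors}
Let $H$ be a finite Hopf algebra over $E$ with non-zero Euler
characteristic. Let $B\not\simeq*$ be an $E$-algebra with a coaction of
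$H$ for which the canonical map $B\wedge_EB\lra B\wedge_EH$ is an
equivalence. Then $B\simeq H$ as algebras with coaction.
\end{cor}

Another is a converse to the results of~\cite{RW,HRW} which makes no
mention of ring spectra.

\begin{cor}\label{cor:spaces}
Let $Y$ be a loop space for which $K(n)_*(Y)$ is finite-dimensional,
with even and odd parts of different dimensions. Then the
$K(n)$-localization $X$ of the space $Y$ is admissible, and $K(n)_*(Y)$
is concentrated in even degrees and has dimension
\[
\prod_{j=0}^n|\pi_j(X)|^{\binom nj}.
\]
\end{cor}

The proof rests on two algebraic results about power operations. In
Section~\ref{sec:groups} we show that every connected finite flat group
scheme over $\pi_0(E)$ with power operations is built by central
extensions from the exterior powers of the $p$-torsion of the formal
group. In Section~\ref{sec:ext} we compute the $\Ext$ groups over the
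ring of power operations which control maps out of these group schemes.
The groups belonging to the top exterior power were computed at height
two by Rezk~\cite[section~11]{Re3}. Section~\ref{sec:even} combines the
two results to treat even Hopf algebras. Section~\ref{sec:euler}
removes the evenness assumption by a calculation with residue fields in
the spirit of~\cite{BR}.

All $E$-algebras are commutative and $K(n)$-local, smash products are
$K(n)$-localized, and $\Map$ denotes the space of $E$-algebra maps. A
\emph{finite Hopf algebra} over $E$ is a cogroup object $H$ in the
$\infty$-category of $E$-algebras for which $\pi_*(H)$ is finitely
generated over $\pi_*(E)$. The last condition is equivalent to
dualizability, see~\cite[section~7]{BR}. The \emph{Euler
characteristic} of $H$ is
\[
\chi(H)=\rank\pi_0(H)-\rank\pi_1(H).
\]

\section{Some results on power operations}\label{sec:ops}

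This section collects the facts that we take from the literature.

\medskip
\noindent
\textbf{Notation}.
We write $\cO=\pi_0(E)$, $\m$ for its maximal ideal, and $A=\cO/p$. Let
$K$ be the smash product over $E$ of the ring spectra
$E/p,E/u_1,\ldots,E/u_{n-1}$, and put $K_*(M)=\pi_*(K\wedge_EM)$. Let
$\G$ be the universal deformation, viewed as a $p$-divisible group over
$\Spec\cO$. We write $\omega_G$ for the cotangent module of a group $G$
at the identity and $G^D$ for a Cartier dual, and we put
$\omega=\omega_\G=\widetilde E^0(S^2)$.

\medskip

By Strickland~\cite{St1}, the subgroups of $\G$ of order $p^m$ are
classified by a local ring $\cO_m$. The universal quotient is an
isogeny $s^*\G\lra t^*\G$, where $s,t\colon\cO\lra\cO_m$ are finite
flat local homomorphisms. The rank $g_m$ of $s$ is the number of
subgroups of order $p^m$ in $(\Q_p/\Z_p)^n$. Let $\Gamma[m]$ be the
$\cO$-linear dual of $\cO_m$ with respect to $s$. Then
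$\Gamma=\bigoplus_m\Gamma[m]$ is the ring of additive power operations.
A $\Gamma$-module is an $\cO$-module $M$ with maps $t^*M\lra s^*M$ over
the rings $\cO_m$ which respect identities and composition of
isogenies~\cite{St2,Re1}. The kernel of Frobenius is classified by a
map $\cO_1\lra A$, and we lift this to an element
$\sigma\in\Gamma[1]$. We have $\sigma a\equiv a^p\sigma\bmod p\Gamma$
for $a\in\cO$.

The ring $\pi_0$ of an $E$-algebra is an algebra over Rezk's monad
$\T$. If $M$ is a free $\cO$-module, then $\T M$ is a polynomial ring
whose completion is $\pi_0$ of the corresponding free $E$-algebra.
By~\cite[theorems~A and~B]{Re1}, torsion-free $\T$-algebras are the
same as torsion-free commutative algebras in $\Gamma$-modules which
satisfy $\sigma b\equiv b^p\bmod p$.

A \emph{$\T$-group} is a finite flat group scheme $G$ over $\cO$ whose
coordinate ring $\cO(G)$ is a Hopf algebra in $\T$-algebras.
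Equivalently, $G$ carries homomorphisms $s^*G\lra t^*G$ which respect
identities and composition, and for which the Frobenius isogeny induces
the relative Frobenius of $G_A$. The quotient of a $\T$-group by a
closed normal $\T$-subgroup is again a $\T$-group. We call $G$
\emph{connected} if $\cO(G)$ is local.

The indecomposables of an augmented $\T$-algebra form a module over a
graded ring $\Delta$ with $\Gamma\subset\Delta\subset\Gamma[1/p]$, and
those of $\T M$ form a free $\Delta$-module if $M$ is free. The
inclusion $\Gamma[m]\subset\Delta[m]$ is dual to the inclusion
$c_m\cO_m\subset\cO_m$, where $c_m$ is the derivative of the universal
isogeny. It follows that $N\mapsto\omega\otimes N$ is an equivalence
from $\Gamma$-modules to $\Delta$-modules. See~\cite[section~8]{St2},
\cite[section~3]{Re2} and~\cite{Re3}. In particular
$\omega^m=\widetilde E^0(S^{2m})$ is a $\Delta$-module for $m\geq1$.

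If $G$ is a $\T$-group then $\omega_G$ is a $\Delta$-module. Since $G$
is a local complete intersection and $G[1/p]$ is \'etale, the cotangent
complex of $G$ at the identity is a two-term free resolution of
$\omega_G$. Hence $G\mapsto\omega_G$ preserves short exact sequences.

We use two results of Burklund, Schlank and Yuan. The first was found
independently by Rezk~\cite{Re4}.

\begin{thm}[\cite{BSY}]\label{thm:BSY}
\begin{itemize}
\item[]
\item[(a)] If $B$ is a $\T$-algebra, every $\cO$-algebra map $B\lra k$
lifts to a unique $\T$-algebra map $B\lra\cO$.
\item[(b)] Let $R$ be an $E$-algebra and let $e\in K_0(R)$ be a
non-zero idempotent. Then there are an algebraically closed field
$k'\supset k$ and an $E$-algebra map $R\lra E(k')$ which sends $e$
to~$1$.
\end{itemize}
\end{thm}
\begin{proof}
Part (a) is~\cite[theorem~3.4]{BSY}. By~\cite[theorem~5.1]{BSY} there
are a perfect $k$-algebra $P$ and a map $R\lra E(P)$ which detects
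nilpotence. The summand of $K\wedge_ER$ cut out by $e$ is a non-zero
compact module, so it stays non-zero over $E(P)$. Thus $e$ has non-zero
image in $K_0(E(P))=P$, and (b) follows.
\end{proof}

For $0\leq j\leq n$ the $E$-cohomology of $K(\Z/p^r,j)$ is free and
even, and the $\T$-groups
\[
\G_j[p^r]=\Spec E^0(K(\Z/p^r,j))
\]
form a $p$-divisible group $\G_j$ of height $\binom nj$ and dimension
$\binom{n-1}{j-1}$. We have $\G_0=\Q_p/\Z_p$ and $\G_1=\G$. The special
fibre of $\G_j$ is connected if $j>0$ and has no multiplicative part if
$j<n$. At a geometric point of characteristic zero, the cup product
identifies $\G_j[p]$ with $\bigwedge^j\G[p]$. This is the calculation
of~\cite{RW}, as interpreted in~\cite{BL} and extended to $E$ and to
all primes in~\cite[section~2.4 and theorem~3.4.1]{HL}. We put
\[
M_j=\Lie(\G_j^D),\qquad M_{-1}=0.
\]
Then $M_j$ is a $\Gamma$-module which is free of rank $\binom{n-1}j$
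over $\cO$, and $M_0=\cO$.

\begin{lem}\label{lem:cotangent}
For $0\leq j\leq n$ there is an isomorphism of $\Delta$-modules
$\omega_{\G_j}\iso\omega\otimes M_{j-1}$.
\end{lem}
\begin{proof}
Let $j\geq1$. The cup product gives a bilinear map
$\G[p^r]\times\G_{j-1}[p^r]\lra\G_j[p^r]$ which commutes with
isogenies. Over an $\cO$-algebra killed by $p^r$, a tangent vector of
$\G$ therefore gives a homomorphism from $\G_{j-1}[p^r]$ to the vector
group $\Lie\G_j$. A homomorphism from a commutative finite flat group
$N$ to a vector group factors through a unique linear map on
$\omega_{N^D}$~\cite[IV.1]{Me}. We obtain maps which are compatible as
$r$ varies and commute with isogenies, and in the limit a map
\[
\Lie\G\otimes\omega_{\G_{j-1}^D}\lra\Lie\G_j
\]
of free $\cO$-modules of equal rank. Modulo $\m$ it is the circle
product with the class $a_{(0)}$ of~\cite{RW}, from the indecomposables
in the Morava $K$-homology of $K(\Z/p,j-1)$ to the primitives in that
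of $K(\Z/p,j)$. These primitives are spanned by the classes
$a_{(0)}\circ a_{(i_2)}\circ\cdots\circ a_{(i_j)}$,
by~\cite[theorem~9.2]{RW} or~\cite[section~2.4]{HL}. So the map is an
isomorphism. Its dual is $\Gamma$-linear, and hence $\Delta$-linear
because the modules are torsion-free.
\end{proof}

\section{Group schemes with power operations}\label{sec:groups}

Let $G$ be a $\T$-group. We call a closed subgroup scheme
$S\subset G[1/p]$ \emph{stable} if the maps $s^*G\lra t^*G$ carry
$s^*S$ into $t^*S$. The aim of this section is the following result.

\begin{thm}\label{thm:groups}
Let $G$ be a connected $\T$-group and let $N\subset G[1/p]$ be a
non-trivial stable normal subgroup. Then for some $1\leq j\leq n$ there
is a closed immersion of $\T$-groups $\G_j[p]\lra G$ whose image is
central and lies in $N$ after inverting $p$. In particular, $G$ has a
central series of $\T$-subgroups whose quotients are among
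$\G_1[p],\ldots,\G_n[p]$.
\end{thm}

We start with two lemmas on finite flat group schemes. Let
$\cO^{\mathrm{sh}}$ be the strict henselization of the discrete
valuation ring $\cO_{(p)}$. The first lemma is an instance of the
familiar principle that a lift of Frobenius forces ordinary reduction.

\begin{lem}\label{lem:ordinary}
If $G$ is a $\T$-group and $Z$ is a commutative flat closed subgroup of
$G_{\cO^{\mathrm{sh}}}$, then the identity component $Z^\circ$ is
diagonalizable.
\end{lem}
\begin{proof}
Let $\kappa$ be an algebraic closure of the fraction field of $A$. It
suffices to show that $G_\kappa$ contains no copy of $\alpha_p$, for
then the Cartier dual of $Z^\circ$ is \'etale.

Over the completion of $\cO_{(p)}$, the identity component of $\G[p]$
has order $p$ and lifts the kernel of Frobenius. The corresponding
isogeny gives a lift of Frobenius on this ring, and a compatible one on
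the coordinate ring of $G$ over it. After a Frobenius equivariant base
change to $W\kappa$, we obtain a lift of Frobenius $\phi$ on
$B=W\kappa\otimes\cO(G)$ which commutes with the coproduct $\psi$. Put
$\delta(b)=(\phi(b)-b^p)/p$. Then
\[
\delta(a+b)=\delta(a)+\delta(b)-w(a,b),\qquad
\delta(ab)=a^p\delta(b)+\delta(a)b^p+p\delta(a)\delta(b),
\]
where $w(a,b)=((a+b)^p-a^p-b^p)/p$.

Suppose that $B\lra\kappa[y]/(y^p)$ is a surjection of Hopf algebras
with $y$ primitive. Lift $y$ to an element $b$ of the augmentation
ideal. We can write
\[
\psi(b)=b\otimes1+1\otimes b+\sum_ib_i'\otimes b_i'',
\]
where $b_i'$ and $b_i''$ lie in the augmentation ideal and, for each
$i$, one of them maps to zero. Both $b_i'\otimes b_i''$ and
$\delta(b_i'\otimes b_i'')$ then map to zero. So the image $f(y)$ of
$\delta(b)$ satisfies
\[
f(y_1+y_2)=f(y_1)+f(y_2)-w(y_1,y_2)
\]
in $\kappa[y_1,y_2]/(y_1^p,y_2^p)$. This is impossible, since $f$ has
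degree less than $p$ and $w$ is non-zero and homogeneous of degree~$p$.
\end{proof}

\begin{lem}\label{lem:immersion}
Let $G'\lra G$ be a homomorphism of finite flat group schemes over
$\cO$ which is injective after inverting $p$. If $G'$ is connected,
then it is a closed immersion.
\end{lem}
\begin{proof}
By Nakayama's lemma we may base change along the quotient map
$\cO\lra Wk$. Replacing $G$ by the closure of the generic image, we
have to show that a generic isomorphism is an isomorphism. The generic
fibre is a $p$-group, so it has a composition series with simple
commutative quotients. Taking closures reduces us to the simple
commutative case. The ramification index of $Wk$ is $1\leq p-1$. By
Raynaud~\cite[proposition~3.3.2]{Ra}, such a group has either a single
finite flat model, or exactly one \'etale and one multiplicative model.
There is no non-trivial map from a connected group to an \'etale group,
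so the claim follows.
\end{proof}

Let $C$ be an algebraic closure of the fraction field of $\cO$. Call a
homomorphism $\cO\lra C$ a \emph{generic point} if it is injective and
$C$ is algebraic over its image. The group $\Aut(C)$ permutes the
generic points transitively. Fix one of them, and let $V\iso\Q_p^n$ be
the rational Tate module of $\G$ there. A lattice $L\subset V$ which
contains the Tate module gives a finite subgroup of $\G$. The quotient
is classified by a generic point $x_L$, whose Tate module is $L$.
Dividing by $\G[p]$ changes a point by an automorphism of $\cO$, so this
construction extends to all lattices in $V$. Each inclusion
$L\subset L'$ is then a $C$-point of some $\cO_m$ with source $x_L$ and
target $x_{L'}$. Let $\Gal_L$ be the Galois group of $C$ over
$x_L(\cO)$.

A \emph{place} is a valuation ring $v$ of $C$ which dominates
$x_L(\cO_{(p)})$. This does not depend on $L$, because $s$ and $t$ are
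finite. The identity component of $\G$ over $v$ determines a line
$V_v\subset V$, and so a line $\ell_v$ in $U=L/pL$. Let
$I_v\subset\Gal_L$ be the inertia group and let $\eta$ be the
cyclotomic character modulo~$p$. We need three standard facts.
\begin{itemize}
\item[(G1)] The map $\Gal_L\lra GL(L)$ is onto. Hence every line in $V$
has the form $V_v$.
\item[(G2)] The group $I_v$ acts on $\ell_v$ through $\eta$. Its image
in $GL(U)$ consists of all automorphisms which preserve $\ell_v$ and
induce the identity on $U/\ell_v$.
\item[(G3)] The image of $\Gal_L$ in the permutations of the fibre of
any finite \'etale $\cO[1/p]$-scheme is generated by the groups $I_v$.
\end{itemize}
The third is purity of the branch locus for the strictly henselian
regular ring $\cO$. The first holds because Drinfeld's rings of level
structures are regular local rings~\cite[proposition~4.3]{Dr}. At level
$p$, the coordinates $z_1,\ldots,z_n$ of a basis of $U$ are regular
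parameters. If the first basis vector spans $\ell_v$, then $v$ lies
over the prime $(z_1)$. The automorphisms in (G2) act trivially modulo
$z_1$, so they lie in the inertia group. The rest of (G2) follows from
the connected-\'etale sequence.

Now let $G$ be a $\T$-group and let $S\subset G[1/p]$ be a stable
subgroup which is commutative and killed by $p$. Write $S(L)$ for its
group of points over $x_L$. This is a functor of $L$, and an element
$g\in\Gal_L$ carries $S(L')$ to $S(gL')$, naturally in $L'$. Let
$S_v^\circ(L)\subset S(L)$ consist of the points of $S$ which reduce to
the identity of $G$ at $v$.

\begin{lem}\label{lem:place}
Let $v$ be a place, let $L'=L+p^{-1}(L\cap V_v)$ and let
$f\colon S(L)\lra S(L')$ be the induced map.
\begin{itemize}
\item[(a)] The group $I_v$ acts on $S_v^\circ(L)$ through $\eta$, and it
acts trivially on $S(L)/S_v^\circ(L)$.
\item[(b)] There is an element $\varphi\in\Aut(C)$, independent of $G$
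and $S$, with $\varphi x_L=x_{L'}$ and
$f\equiv\varphi\bmod S_v^\circ(L')$.
\item[(c)] The kernel of $f$ is $S_v^\circ(L)$, and its image is a
complement to $S_v^\circ(L')$.
\end{itemize}
\end{lem}
\begin{proof}
The closure $Z$ of $S$ in $G_{\cO^{\mathrm{sh}}}$ has diagonalizable
identity component by Lemma~\ref{lem:ordinary}. This gives (a).

The isogeny $L\subset L'$ reduces to Frobenius at $v$, so the reduction
of $x_{L'}$ is the $p$-th power of that of $x_L$. Choose $\varphi$ with
$\varphi x_L=x_{L'}$ and $\varphi v=v$. After adjusting it by an
element of the decomposition group, we may assume that it induces the
$p$-th power map on the residue field of $v$. Then $f$ and $\varphi$
both reduce to the relative Frobenius of $G$, which proves (b).

By (b), $f$ induces a bijection
$S(L)/S_v^\circ(L)\lra S(L')/S_v^\circ(L')$. On $Z^\circ$ it induces a
homomorphism of diagonalizable groups killed by $p$ which lifts
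Frobenius. Such a homomorphism is trivial, and (c) follows.
\end{proof}

\begin{prop}\label{prop:simple}
Suppose that $S$ is non-zero and has no proper non-zero stable
subgroup. Then for some $0\leq j\leq n$ there is an isomorphism
$\G_j[p][1/p]\iso S$ which commutes with isogenies.
\end{prop}
\begin{proof}
We will construct an action of the Lie algebra $\mathfrak{gl}(U)$ on
$S(L)$ with the weights of an exterior power.

\smallskip
\noindent
Step 1: weights.
A \emph{frame} of $U$ is a decomposition
$U=\ell_1\oplus\cdots\oplus\ell_n$ into lines. Lift it to a
decomposition $L=L_1\oplus\cdots\oplus L_n$, and put
$L_a=\bigoplus_ip^{-a_i}L_i$ for $a\in\Z^n$. The inclusions between
these lattices give commuting operators $\xi_1,\ldots,\xi_n$ on
$\bigoplus_aS(L_a)$, where $\xi_i$ raises $a_i$ by one. By (G1) and
Lemma~\ref{lem:place}(c), this space is the direct sum of the kernel
and the image of $\xi_i$. Let $e_i$ be the projection onto the kernel.
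It commutes with every $\xi_l$, and therefore with every $e_l$. We
obtain a decomposition
\[
S(L)=\bigoplus_{J\subset\{1,\ldots,n\}}S_J,
\]
where $e_i$ acts on $S_J$ as $1$ if $i\in J$ and as $0$ otherwise.

Let $h_i=\bigoplus_{l\neq i}\ell_l$. On $S(L)$ the image of $e_i$ is
the kernel of $S(L)\lra S(L+p^{-1}L_i)$, which depends only on
$\ell_i$. Its kernel is the image of the value of $S$ on the preimage
of $h_i$ in $L$, which depends only on $h_i$. We may therefore write
$e_i=e(\ell_i,h_i)$. These idempotents are intrinsic to the point
$x_L$, so they are transported by $\Aut(C)$. For $g\in I_v$ and any
complement $h$ of $\ell_v$ we have
\begin{equation}\label{eqn:inertia}
g=\eta(g)\,e(\ell_v,h)+1-e(\ell_v,gh)
\end{equation}
on $S(L)$. Indeed, by Lemma~\ref{lem:place}(a) both sides act as
$\eta(g)$ on $S_v^\circ(L)$ and as the identity on the quotient, and
both carry the kernel of $e(\ell_v,h)$ to that of $e(\ell_v,gh)$.

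Let $\tau\in GL(U)$ be a transvection and let $\ell$ be the image of
$\tau-1$. By (G1) and (G2), $\tau$ lifts to some $I_v$ with
$\ell_v=\ell$. By~\eqref{eqn:inertia} all such lifts act on $S(L)$ by
the same operator $\rho(\tau)$. Hence $\rho$ is multiplicative on
transvections with the same line $\ell$, and
\begin{equation}\label{eqn:conj}
g\rho(\tau)g^{-1}=\rho(g\tau g^{-1})\qquad(g\in\Gal_L).
\end{equation}
Choose a basis of $U$ adapted to the frame, let $\epsilon_{ab}$ be the
matrix units, and put $N_{ab}=\rho(1+\epsilon_{ab})-1$ for $a\neq b$.
Then $N_{ab}=e_aN_{ab}(1-e_a)$. Moreover $N_{ab}$ commutes with $e_c$
for $c\neq a,b$, since $1+\epsilon_{ab}$ preserves $\ell_c$ and $h_c$.
So $N_{ab}$ kills $S_J$ if $a\in J$, and otherwise
\begin{equation}\label{eqn:N}
N_{ab}S_J\subset S_{J\cup\{a,b\}}\oplus S_{(J\cup\{a\})\setminus\{b\}}.
\end{equation}

\smallskip
\noindent
Step 2: all weights have the same size.
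By~\eqref{eqn:N}, the subspace $S^{\geq j}(L)=\bigoplus_{|J|\geq j}S_J$
is preserved by the operators $\rho(1+\epsilon_{ab})$. These come from
elements of $\Gal_L$ whose images generate $SL(U)$, and $SL(U)$ is
transitive on frames. Hence $S^{\geq j}(L)$ does not depend on the
frame. It is therefore transported by $\Aut(C)$, and it defines a
closed subgroup scheme $S^{\geq j}\subset S$. Any two lattices occur in
a common family $L_a$, and the $\xi_i$ commute with the $e_l$, so
$S^{\geq j}$ is stable. By minimality there is a $j$ such that $S_J=0$
unless $|J|=j$. It follows that $N_{ab}$ maps $S_J$ to
$S_{(J\cup\{a\})\setminus\{b\}}$ if $b\in J$ and $a\notin J$, and kills
$S_J$ otherwise.

\smallskip
\noindent
Step 3: the Galois module.
Regard the subsets $J$ as elements of $\Z^n$. We claim that
$\epsilon_{aa}\mapsto e_a$, $\epsilon_{ab}\mapsto N_{ab}$ makes $S(L)$ a
$\Z^n$-graded $\mathfrak{gl}(U)$-module. Step 2 gives the brackets with
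the $e_c$. If $\epsilon_{ab}$ and $\epsilon_{cd}$ commute, then so do
$N_{ab}$ and $N_{cd}$ by~\eqref{eqn:conj}. For distinct $a,b,c$, the
same equation gives
\[
(1-N_{bc})(1+N_{ab})(1+N_{bc})=(1+N_{ab})(1+N_{ac}),
\]
and comparing degrees shows that $[N_{ab},N_{bc}]=N_{ac}$. Finally, the
operator $(1+N_{ab})(1-N_{ba})(1+N_{ab})$ comes from an element of
$\Gal_L$ which interchanges $\ell_a$ and $\ell_b$ and fixes the other
lines, so it permutes the $S_J$ accordingly. If $a\in J$, $b\notin J$
and $z\in S_J$, it sends $z$ to $z-N_{ba}z-N_{ab}N_{ba}z$. The component
in $S_J$ must vanish, so $N_{ab}N_{ba}z=z$. Together with the same
statement for $(b,a)$ this gives $[N_{ab},N_{ba}]=e_a-e_b$, and proves
the claim.

In any graded module whose weights are subsets of size $j$, the last
relation shows that the root operators give isomorphisms between all
the weight spaces. The universal such module generated by a highest
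weight vector of weight $\{1,\ldots,j\}$ therefore has dimension at
most $\binom nj$. It maps onto $\bigwedge^jU$, so it is $\bigwedge^jU$.
All vectors of $S_{\{1,\ldots,j\}}$ are highest weight vectors. Thus we
have a map of graded $\mathfrak{gl}(U)$-modules
\begin{equation}\label{eqn:iso}
{\textstyle\bigwedge^j}U\otimes S_{\{1,\ldots,j\}}\lra S(L).
\end{equation}
It is bijective in one weight, and so in all of them.

The source of~\eqref{eqn:iso} is $S'(L)$, where $S'$ is a direct sum of
copies of $\G_j[p][1/p]$, and Step~1 applies to $S'$ as well. By
construction~\eqref{eqn:iso} commutes with the $e_i$ and with the
$\rho(1+\epsilon_{ab})$. By conjugation it commutes with every
$e(\ell,h)$. By~\eqref{eqn:inertia} it then commutes with every $I_v$,
and by (G3) with $\Gal_L$. So it comes from an isomorphism of group
schemes $S'\iso S$, and this respects the idempotents $e(\ell,h)$ at
every generic point.

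\smallskip
\noindent
Step 4: isogenies.
Identify $S'$ with $S$, and let $L\subset L'$ have index $p$. By (G1)
this inclusion has the form in Lemma~\ref{lem:place} for some $v$. We
have two maps $S(L)\lra S(L')$, one from $S$ and one from $S'$. They
have the same image, because this image is the kernel of one of the
idempotents at $L'$. They agree modulo $S_v^\circ(L')$ by
Lemma~\ref{lem:place}(b), so they are equal by
Lemma~\ref{lem:place}(c). Every inclusion of lattices is a composite of
inclusions of index $p$, so $S'\iso S$ commutes with all isogenies. By
minimality $S'$ has only one summand.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
The geometric fibres of $G[1/p]$ are $p$-groups. So the series of
stable subgroups $N_0=N$, $N_{i+1}=[N_i,G[1/p]]N_i^p$ reaches the
trivial group, and its last non-trivial term is central and killed by
$p$. Let $S$ be a minimal non-zero stable subgroup of that term.
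Proposition~\ref{prop:simple} gives an injective homomorphism
$f\colon\G_j[p][1/p]\lra G[1/p]$ with image $S$ which commutes with
isogenies.

Let $Z$ be the closure of the graph of $f$ in $\G_j[p]\times G$ over
$\cO^{\mathrm{sh}}$. By Lemma~\ref{lem:place}(c), $f$ respects identity
components over $\cO^{\mathrm{sh}}$. The projection $Z\lra\G_j[p]$
therefore induces generic isomorphisms on identity components and on
\'etale quotients. The identity components are diagonalizable by
Lemma~\ref{lem:ordinary}, so both of these maps are isomorphisms. Hence
$f$ extends over $\cO^{\mathrm{sh}}$. Its matrix on coordinate rings has
entries in $\cO[1/p]\cap\cO^{\mathrm{sh}}=\cO$, so $f$ extends to a
homomorphism $\G_j[p]\lra G$. By flatness this is a central map of
$\T$-groups.

If $j=0$, we obtain $p$ distinct $\T$-algebra maps $\cO(G)\lra\cO$.
This contradicts Theorem~\ref{thm:BSY}(a), since $G$ is connected. So
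$j\geq1$, and $f$ is a closed immersion by Lemma~\ref{lem:immersion}.
The last assertion follows by induction on the order of $G$.
\end{proof}

\section{Calculations with Dieudonn\'e crystals}\label{sec:ext}

The modules $M_j$ turn out to be dual to the powers of $\omega$ in the
following sense.

\begin{thm}\label{thm:ext}
For $0\leq j\leq n-1$ and $m\geq0$,
\[
\Ext^q_\Gamma(M_j,\omega^m)\iso
\begin{cases}
\Z_p&\text{if $q=j=m$},\\
0&\text{otherwise}.
\end{cases}
\]
\end{thm}

We prove this by lowering $j$ and $m$ together. To do so we first
describe $\Delta$ as a right $\Gamma$-module. Put $\theta=\sigma/p$ and
$\Delta_r=\Delta\cap p^{-r}\Gamma$. The derivative of Frobenius is
zero, so $\theta\in\Delta$.

\begin{lem}\label{lem:filtration}
We have $\Delta_r=\sum_{i\leq r}\cO\theta^i\Gamma$. For $r\geq1$, the
map $a\otimes\gamma\mapsto a\theta^r\gamma$ is an isomorphism of
$(\cO,\Gamma)$-bimodules
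\[
A\otimes_\cO\Gamma\lra\Delta_r/\Delta_{r-1},
\]
where $\cO$ maps to $A$ by $a\mapsto a^{p^r}$.
\end{lem}
\begin{proof}
Modulo $p$, the linearization of
$\sigma\colon\Gamma[m-1]\lra\Gamma[m]$ is dual to the closed immersion
which sends a subgroup of $\G_A^{(p)}$ to its preimage under Frobenius.
Hence it is split injective. We can therefore choose inductively a basis
of each $\Gamma[m]$ which contains $\sigma$ times the basis of
$\Gamma[m-1]$. This gives a set $\mathcal B$ of homogeneous elements
for which the $\sigma^ib$, with $i\geq0$ and $b\in\mathcal B$, form a
basis of $\Gamma$ over $\cO$.

Let $\Delta'\subset\Delta$ be spanned by the elements $\theta^ib$. In
degree $m$ exactly $g_{m-r}$ basis elements have $i\geq r$. So the
inclusion $\Gamma[m]\subset\Delta'[m]$ has determinant $p^d$, where
$d=g_{m-1}+\cdots+g_0$. The determinant of $\Gamma[m]\subset\Delta[m]$
is the norm of $c_m$. This is a unit in $\cO[1/p]$, hence a unit times
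a power of $p$, and we can compute the exponent at a place $v$. There
the identity component of $\G$ is $\mu_{p^\infty}$, and the derivative
of the isogeny with kernel $Z$ is a unit times the order of
$Z\cap\mu_{p^\infty}$. Exactly $g_{m-r}$ of the subgroups of order
$p^m$ contain $\mu_{p^r}$, so the exponent is again $d$. Thus
$\Delta'=\Delta$.

It follows that $\Delta_r$ has a basis consisting of the $\theta^ib$
with $i<r$ and the $\theta^r\sigma^ib$ with $i\geq0$. The latter form a
basis of $\Delta_r/\Delta_{r-1}$ over $A$. Finally,
$\theta^ra-a^{p^r}\theta^r$ lies in
$\Delta\cap p^{1-r}\Gamma=\Delta_{r-1}$, so the displayed map is well
defined.
\end{proof}

\begin{lem}\label{lem:shift}
Let $0\leq j\leq n-1$, and let $N$ be a $\Gamma$-module which is
finitely generated over $\cO$. Then
\[
\Ext^q_\Gamma(M_j,\omega\otimes N)\iso\Ext^{q-1}_\Gamma(M_{j-1},N).
\]
\end{lem}
\begin{proof}
We use the contravariant Dieudonn\'e crystal of~\cite{BBM}. Let $D_r$
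be the value of the crystal of the Frobenius twist $(\G_j)_A^{(p^r)}$
on the divided power thickening $\cO\lra A$. It is free over $\cO$, and
functoriality over the rings $\cO_m$ makes it a $\Gamma$-module. The
Hodge sequence
\[
0\to\omega_{\G_j}\lra D_0\lra M_j\to0
\]
is $\Gamma$-linear. So are the Frobenius and Verschiebung maps
$\mathsf F\colon D_{r+1}\lra D_r$ and $\mathsf V\colon D_r\lra D_{r+1}$,
whose composites are multiplication by $p$. The cokernel of $\mathsf V$
is a Frobenius twist of $M_j/p$, see~\cite[section~4.3]{BBM}. We regard
$\mathsf V$ as an inclusion and put
\[
D_\infty=\bigcup_rD_r\subset D_0[1/p].
\]

The Frobenius isogeny of $\G_A$ induces the relative Frobenius on
$(\G_j)_A$ and on its twists. Hence the linearization of $\sigma$ on
$D_r/p$ is $\mathsf F$, and
$\cO\sigma D_r+pD_r=\mathsf FD_{r+1}=pD_{r+1}$. In other words,
\[
D_{r+1}=D_r+\cO\theta D_r.
\]
By Lemma~\ref{lem:filtration}, $D_\infty$ is a $\Delta$-module and
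$D_r=\Delta_rD_0$.

The same lemma shows that the derived tensor product
$\Delta\otimes^{\mathrm L}_\Gamma M_j$ is concentrated in degree zero.
It is filtered by the submodules $\Delta_r\otimes_\Gamma M_j$, and for
$r\geq1$ the $r$-th quotient is free over $A$ of the same rank as
$M_j$. Since $\omega_{\G_j}$ is a $\Delta$-submodule of $D_\infty$,
there is a map
\[
\Delta\otimes_\Gamma M_j\lra D_\infty/\omega_{\G_j}
\]
which sends the $r$-th stage onto $D_r/\omega_{\G_j}$. It is bijective
on the zeroth stage. On each higher quotient it is a surjection between
free $A$-modules of equal rank. So it is an isomorphism, and we have an
exact sequence of $\Delta$-modules
\begin{equation}\label{eqn:key}
0\to\omega_{\G_j}\lra D_\infty\lra
\Delta\otimes^{\mathrm L}_\Gamma M_j\to0.
\end{equation}

As $j<n$, the special fibre of $\G_j$ has no multiplicative part, so
$\mathsf V$ is nilpotent modulo $\m$. Thus $D_\infty$ is a flat
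$\cO$-module with $k\otimes_\cO D_\infty=0$. The same holds for every
$Y=\Delta\otimes_\cO\cdots\otimes_\cO\Delta\otimes_\cO D_\infty$,
because each $k\otimes_\cO\Delta[m]$ has finite length as a right
$\cO$-module. For such $Y$ all the groups $\Ext^q_\cO(Y,-)$ vanish on
modules of finite length. Passing to the limit, they vanish on finitely
generated modules. The bar resolution now gives
$\Ext^*_\Delta(D_\infty,\omega\otimes N)=0$. From~\eqref{eqn:key} and
Lemma~\ref{lem:cotangent} we obtain
\[
\Ext^q_\Gamma(M_j,\omega\otimes N)
\iso\Ext^{q-1}_\Delta(\omega_{\G_j},\omega\otimes N)
\iso\Ext^{q-1}_\Gamma(M_{j-1},N).\qedhere
\]
\end{proof}

The induction starts from an additive form of
Theorem~\ref{thm:BSY}(a). We include a direct proof;
compare~\cite[section~3]{BSY} and~\cite{Re4}. Let $k[\sigma]$ be the
twisted polynomial ring with $\sigma a=a^p\sigma$, acting on $k$
through the $p$-th power map.

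\begin{lem}\label{lem:base}
If $M$ is a $\Gamma$-module which is free over $\cO$, then
$\Ext^q_\Gamma(M,A)=0$ for $q>0$, and reduction modulo $\m$ is a
bijection
\[
\Hom_\Gamma(M,A)\lra\Hom_{k[\sigma]}(M/\m M,k).
\]
\end{lem}
\begin{proof}
Since $k$ is algebraically closed, it is a divisible module over the
principal ideal domain $k[\sigma]$, and hence an injective one. Using a
free resolution of $M$, it therefore suffices to prove bijectivity for
$M=\Gamma$. In that case the target is an inverse limit of the artinian
rings $Y_m=\cO_m/s(\m)\cO_m$, and the components of our map are the
homomorphisms $t_m\colon A\lra Y_m$ induced by $t$.

The ring $Y_m$ classifies isogenies out of the constant deformation
which lift the $m$-th power of Frobenius. A homomorphism of
$p$-divisible groups has at most one lift to given deformations. So
$t_m$ is injective on tangent spaces, and hence surjective. Over
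$A/\m^i$, multiplication by $p^r$ on the special fibre lifts, for large
$r$, to an isogeny from the constant deformation to
$\G$~\cite[lemma~1.1.3]{Ka}. On the Honda formal group $p^r$ is the
$nr$-th power of Frobenius, so $\ker t_{nr}\subset\m^i$. The kernels of
the $t_m$ thus define the $\m$-adic topology, and $A\iso\lim_mY_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
If $m>j$, repeated use of Lemma~\ref{lem:shift} ends at $M_{-1}=0$. If
$m\leq j$, it gives
$\Ext^q_\Gamma(M_j,\omega^m)\iso\Ext^{q-m}_\Gamma(M_{j-m},\cO)$. The
groups $\Ext^*_\Gamma(M_i,\cO)$ are computed by a complex of
$p$-complete torsion-free groups whose reduction modulo $p$ computes
$\Ext^*_\Gamma(M_i,A)$. If $i>0$ then $\G_i$ is connected, so $\sigma$
is nilpotent on $M_i/\m M_i$. By Lemma~\ref{lem:base} the reduction is
acyclic, and so is the complex. If $i=0$, the cohomology of the
reduction is $\F_p$ in degree zero, generated by the identity of $\cO$.
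The cohomology of the complex is then $\Z_p$ in degree zero.
\end{proof}

For a connected $\T$-group $G$ and $m\geq1$ we put
\[
\Pi_m(G)=\Ext^m_\Delta(\omega_G,\omega^m).
\]

\begin{cor}\label{cor:Pi}
Let $G$ be a connected $\T$-group.
\begin{itemize}
\item[(a)] We have $\Ext^q_\Delta(\omega_G,\omega^m)=0$ for $q\neq m$,
and $\Pi_m$ preserves short exact sequences of connected $\T$-groups.
\item[(b)] The group $\Pi_m(\G_j[p])$ is $\Z/p$ if $m=j$ and zero
otherwise. In general $\Pi_m(G)$ is a finite $p$-group which vanishes
for $m>n$, and $G$ has order $\prod_m|\Pi_m(G)|^{\binom nm}$.
\item[(c)] A map $G'\lra G$ of connected $\T$-groups which is injective
on every $\Pi_m$ is a closed immersion.
\end{itemize}
\end{cor}
\begin{proof}
Lemma~\ref{lem:cotangent} gives
$\omega_{\G_j[p]}\iso\omega\otimes M_{j-1}/p$, so
\[
\Ext^q_\Delta(\omega_{\G_j[p]},\omega^m)
\iso\Ext^q_\Gamma(M_{j-1}/p,\omega^{m-1}).
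\]
By Theorem~\ref{thm:ext} this is $\Z/p$ if $q=m=j$ and zero otherwise.
Parts (a) and (b) now follow from Theorem~\ref{thm:groups} and the
exactness of $G\mapsto\omega_G$.

For (c), suppose that the kernel of $G'[1/p]\lra G[1/p]$ is not
trivial. Theorem~\ref{thm:groups} gives a central $\T$-subgroup
$\G_j[p]\subset G'$ which maps trivially to $G$. By (a) and (b) it
contributes a subgroup of order $p$ to the kernel of
$\Pi_j(G')\lra\Pi_j(G)$, which is a contradiction. Now apply
Lemma~\ref{lem:immersion}.
\end{proof}

\section{Even Hopf algebras}\label{sec:even}

The vanishing in Corollary~\ref{cor:Pi} makes the Goerss-Hopkins
spectral sequence~\cite{GH} for maps into $E$ collapse.

\begin{prop}\label{prop:points}
Let $R$ be an $E$-algebra with $\pi_1(R)=0$ and with $\pi_0(R)$
isomorphic as a $\T$-algebra to $\cO(G)$, where $G$ is a connected
$\T$-group. Then $\Map(R,E)$ is non-empty and connected, and there are
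natural isomorphisms $\pi_m\Map(R,E)\iso\Pi_m(G)$ for $m\geq1$.
\end{prop}
\begin{proof}
Let $R_\bullet\lra R$ be the standard simplicial resolution by free
$E$-algebras, and let $B_\bullet\lra\cO(G)$ be the standard resolution
by free $\T$-algebras. Each $B_q$ is a polynomial ring with completion
$\pi_0(R_q)$. The space $\Map(R,E)$ is the totalization of
$\Map(R_\bullet,E)$, and the components of $\Map(R_q,E)$ correspond to
the $\T$-algebra maps $B_q\lra\cO$. By Theorem~\ref{thm:BSY}(a) the
counit is the only $\T$-algebra map $\cO(G)\lra\cO$, so only the
components which it determines contribute.

Let $P_q$ be the indecomposables of $B_q$ for the resulting
augmentation. The $i$-th homotopy group of the relevant component is
$\Hom_\Delta(P_q,\widetilde E^0(S^i))$, which vanishes for odd $i$.
Each $P_q$ is a free $\Delta$-module, and $P_\bullet$ computes the
cotangent complex of $G$ at the identity. So $P_\bullet$ is a free
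resolution of $\omega_G$, and the homotopy spectral sequence has
\[
\mathrm E_2^{q,2m}=\Ext^q_\Delta(\omega_G,\omega^m),\qquad
\mathrm E_2^{q,2m-1}=0\qquad(m\geq1).
\]
By Corollary~\ref{cor:Pi}, these groups are concentrated in the
bidegrees $(m,2m)$ with $1\leq m\leq n$. The obstructions to the
existence of a point lie in the groups $\mathrm E_2^{i+1,i}$, and those
to its uniqueness up to homotopy lie in the groups $\mathrm E_2^{i,i}$,
for $i\geq1$~\cite{Bo}. All of them vanish. There is no room for a
differential, so the spectral sequence converges completely and
$\pi_m\Map(R,E)\iso\mathrm E_2^{m,2m}$.
\end{proof}

\begin{thm}\label{thm:even}
Let $H$ be a finite Hopf algebra over $E$ for which $\pi_*(H)$ is free
and even. Then $X=\Map(H,E)$ is admissible, the map $H\lra E^X$ is an
equivalence, and $H$ has rank $\prod_j|\pi_j(X)|^{\binom nj}$.
\end{thm}
\begin{proof}
Let $G$ be the $\T$-group $\Spec\pi_0(H)$. The idempotents of
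$\pi_0(H)$ split $H$ as a product of $E$-algebras $H_g$ indexed by
$g\in G(k)$, and $H_1$ is a Hopf algebra whose $\T$-group is connected.
By Theorem~\ref{thm:BSY}(a), $g$ lifts to a $\T$-algebra map to $\cO$.
Translation by this lift identifies $\pi_0(H_g)$ with $\pi_0(H_1)$ as a
$\T$-algebra. By Proposition~\ref{prop:points}, each $\Map(H_g,E)$ is
non-empty and connected, so $\pi_0(X)=G(k)$. Translation by a point of
$X$ identifies the evaluation map for $H_g$ with that for $H_1$. We may
therefore assume that $G$ is connected. Then $X$ is a connected
admissible loop space with $\pi_m(X)=\Pi_m(G)$.

Refining the Whitehead tower of $BX$ and looping, we obtain maps of
connected loop spaces
\[
*=X_0\lra X_1\lra\cdots\lra X_r=X
\]
and fibre sequences of loop maps
$X_i\lra X_{i+1}\lra K(\Z/p,m_i)$, with $1\leq m_i\leq n$, which are
short exact on homotopy groups. We prove the following by induction
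on~$i$.
\begin{itemize}
\item The module $E^*(X_i)$ is finitely generated, free and even, and
$G_i=\Spec E^0(X_i)$ is a connected $\T$-group.
\item The groups $\Pi_m(G_i)$ and $\pi_m(X_i)$ have the same order for
all $m$.
\item The evaluation map $G_i\lra G$ is a closed immersion.
\end{itemize}

Assume this for $i$. The composite
$\pi_0(H)\lra E^0(X_{i+1})\lra E^0(X_i)$ is onto, so a basis of
$E^*(X_i)$ lifts to $E^*(X_{i+1})$. By the Leray-Hirsch theorem these
lifts form a basis of $E^*(X_{i+1})$ over $E^*(K(\Z/p,m_i))$. This
proves the first assertion for $i+1$ and gives a short exact sequence
of $\T$-groups
\[
1\to G_i\lra G_{i+1}\lra\G_{m_i}[p]\to1.
\]
The second assertion then follows from Corollary~\ref{cor:Pi}. Now
consider the composite
\[
X_{i+1}\lra\Map(E^{X_{i+1}},E)\lra\Map(H,E)=X.
\]
It is the given map, so by Proposition~\ref{prop:points} the composite
\[
\pi_m(X_{i+1})\lra\Pi_m(G_{i+1})\lra\Pi_m(G)
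\]
is injective. The first two groups have the same order. Hence the first
map is bijective and the second is injective.
Corollary~\ref{cor:Pi}(c) gives the third assertion.

For $i=r$ we obtain a closed immersion $\Spec E^0(X)\lra G$. By
Corollary~\ref{cor:Pi}(b) both groups have order
$\prod_m|\pi_m(X)|^{\binom nm}$, so it is an isomorphism.
\end{proof}

\section{The case of non-zero Euler characteristic}\label{sec:euler}

It remains to show that evenness is automatic when $\chi(H)\neq0$. The
product on $K$ is not commutative at $p=2$, so we recall what is true
at all primes. By Strickland~\cite[sections~3 and~4]{St3}, $K$ is
associative and its Bocksteins $\beta_0,\ldots,\beta_{n-1}$ are
derivations which generate an exterior algebra. Under the K\"unneth
isomorphism, the symmetry of the smash product corresponds to
\begin{equation}\label{eqn:symmetry}
T\circ\prod_i(1+\lambda_i\,\beta_i\otimes\beta_i)
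\end{equation}
for certain $\lambda_i\in K_*$, where $T$ is the usual graded
interchange. Thus $K_*(H)$ is a commutative Hopf algebra with respect
to this symmetry. In particular, two-sided ideals which are preserved
by the $\beta_i$ commute with each other, and an element which is
killed by all the $\beta_i$ obeys the ordinary sign rule.

\begin{lem}\label{lem:blocks}
Let $H$ be a finite Hopf algebra over $E$, and let $\fa$ be the
augmentation ideal of $K_*(H)$. As a graded vector space, $K_*(H)$ is a
direct sum of copies of $\bigoplus_r\fa^r/\fa^{r+1}$.
\end{lem}
\begin{proof}
Choose a complete set of primitive orthogonal idempotents $e_i$ in
$K_0(H)$. Enlarging the algebraically closed field $k$ keeps them
primitive and does not affect the claim. By Theorem~\ref{thm:BSY}(b) we
may therefore assume that there are $E$-algebra maps
$f_i\colon H\lra E$ with $f_i(e_i)=1$.

The graded module $K_*(H)e_i$ is an indecomposable projective. Its
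unique simple quotient is then $K_*$, with the action given by $f_i$.
Hence every maximal graded ideal of $K_*(H)$ is the kernel of some
$K_*(f_i)$. These ideals are preserved by the Bocksteins, so they
commute, and their product is nilpotent. By the Chinese remainder
theorem, $K_*(H)$ is the product of its quotients by high powers of the
distinct maximal graded ideals. Translation by $f_i$ is an automorphism
of the $E$-algebra $H$ which carries the kernel of $K_*(f_i)$ to $\fa$.
So all these quotients are isomorphic to $K_*(H)/\fa^r$ for large $r$.
\end{proof}

\begin{prop}\label{prop:euler}
If $H$ is a finite Hopf algebra over $E$ with $\chi(H)\neq0$, then
$\pi_*(H)$ is free and even.
\end{prop}
\begin{proof}
We have $\chi(H)=\dim_kK_0(H)-\dim_kK_1(H)$. By
Lemma~\ref{lem:blocks}, the algebra $P=\bigoplus_r\fa^r/\fa^{r+1}$ also
has non-zero Euler characteristic with respect to the internal degree.
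With the grading by $r$, it is a connected commutative Hopf algebra for
the symmetry~\eqref{eqn:symmetry}, and it is generated by the primitive
elements $\fa/\fa^2$.

If $P\neq K_*$, choose a non-zero homogeneous $z\in\fa/\fa^2$ which is
killed by all the $\beta_i$. It generates an ordinary Hopf algebra
$K_*[z]/(z^d)$, and $P$ is a connected module coalgebra over this. By
the theorem of Milnor and Moore~\cite[theorem~4.4]{MM},
\[
P\iso K_*[z]/(z^d)\otimes_{K_*}P/zP
\]
as graded vector spaces. Suppose that $z$ has odd internal degree. Then
$d=2$ if $p$ is odd, and $d>1$ is a power of $2$ if $p=2$. In either
case the first factor has Euler characteristic zero, which is
impossible. So $z$ is even.

The quotient $P/zP$ is a Hopf algebra of the same kind, with fewer
generators and non-zero Euler characteristic. By induction $P$ is even,
and hence so is $K_*(H)$. Successive use of the Bockstein sequences and
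Nakayama's lemma shows that $\pi_*(H)$ is free and even;
compare~\cite[proposition~8.4]{HS} and~\cite[section~5]{BR}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:euler} shows that (a) implies (b), and
Theorem~\ref{thm:even} shows that (b) implies (c). If $X$ is any
$\pi$-finite space, then $E^*(X)$ is finitely generated, and its Euler
characteristic is the number of homotopy classes of maps
$B\Z_p^n\lra X$~\cite[section~4.8]{Lu}. So $E^X$ satisfies (a) for
every admissible loop space $X$, and in particular (c) implies (a).

On admissible spaces the functor $X\mapsto E^X$ is fully
faithful~\cite{HL,BSY}, and it takes finite products to coproducts. It
is therefore fully faithful on group objects, and (c) identifies its
essential image.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torsors}]
Theorem~\ref{thm:BSY}(b) with $e=1$ gives a map $B\lra E(k')$. Base
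change along this map shows that $E(k')\wedge_EB\simeq E(k')\wedge_EH$.
Hence $K_*(B)$ is finite-dimensional and even, and $\pi_*(B)$ is
finitely generated, free and even. The ring $\pi_0(B)$ has a $k$-point,
which lifts to a $\T$-algebra map to $\cO$ by
Theorem~\ref{thm:BSY}(a). Base change along this map gives an
isomorphism of $\T$-algebras $\pi_0(B)\iso\pi_0(H)$.
Proposition~\ref{prop:points} applies to the factor of $B$ which
corresponds to the identity component, and it provides an $E$-algebra
map $B\lra E$. Base change of $B\wedge_EB\simeq B\wedge_EH$ along this
map gives the required equivalence $B\simeq H$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spaces}]
Since $K(n)_*(Y)$ is finite-dimensional, $H=E^Y$ is a finite Hopf
algebra over $E$, and $\chi(H)\neq0$ by assumption. By
Theorem~\ref{thm:main}, the space $X=\Map(H,E)$ is admissible and
$H\lra E^X$ is an equivalence. The canonical map $Y\lra X$ induces a
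left inverse to this equivalence, so it is a $K(n)$-equivalence. For
any space $Z$, the space of maps from $Z$ to $X$ is $\Map(H,E^Z)$.
Hence $X$ is $K(n)$-local, and it is the $K(n)$-localization of $Y$.
Evenness and the dimension formula follow from
Proposition~\ref{prop:euler} and Theorem~\ref{thm:even}.
\end{proof}

\end{document}
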